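\documentclass[a4paper]{amsart}
\usepackage[left=32truemm,right=32truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\d{\mathrm{d}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\fr}{{\mathsf{free}}}
\newcommand{\dg}{{\mathsf{diag}}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\e}{\epsilon}

\begin{document}

\title[Mixed norm estimates for the light ray transform]
{Sharp mixed norm estimates for the light ray transform and a conjecture of Wolff}
\author{Claude}
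\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all exponents for which the X-ray transform restricted to light rays in $\R^d$, $d\ge4$, maps $L^p$ to $L^qL^r$, locally or globally. A one-sheeted hyperboloid shows that the range conjectured by Wolff is too large in every dimension $d\ge5$. On the corrected range we prove strong type estimates with no loss of derivatives, including the endpoint. The proof compares two random chains of light rays and rests on the way a ray meets one or two light cones.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $d\ge3$. A light ray in $\R^d=\R\times\R^{d-1}$ is a line with direction $(1,\omega)$, where $\omega\in\mathbb S^{d-2}$. The light ray transform is
\[
Xf(\omega,y)=\int_\R f(t,y+t\omega)\,\d t,\qquad (\omega,y)\in\mathbb S^{d-2}\times\R^{d-1}.
\]
We ask for which $1\le p,q,r\le\infty$ one has
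\begin{equation}\label{main}
\|Xf\|_{L^q_\omega L^r_y}:=\big\|\,\|Xf(\omega,\cdot)\|_{L^r(\R^{d-1})}\big\|_{L^q(\mathbb S^{d-2})}\lesssim\|f\|_{L^p(\R^d)}.
\end{equation}
We say that \eqref{main} holds \emph{globally} if it holds for all $f\in L^p$, and \emph{locally} if it holds for those $f$ supported in a fixed ball. The choice of the ball is immaterial, by translation and dilation. Such estimates measure how efficiently light rays can be packed into a small set. They are the counterpart, for the light cone, of the X-ray estimates connected with the Kakeya problem.

Testing \eqref{main} on a small ball and on a plank tangent to the light cone gives
\begin{align}
\frac dp&\le1+\frac{d-1}r,\label{c:ball}\\
\frac dp&\le\frac{d-2}q+\frac dr,\label{c:plank}
\end{align}
and a thin neighborhood of the cone gives $r\le dp/2$. In the appendix to his paper on bilinear cone restriction, Wolff \cite{Wolff} proposed that these three conditions are essentially sufficient. Equality holds in all three at a single point, where the conjecture reads as follows.\footnote{Conjecture~\ref{c:wolff} and the range of $p$ quoted below from \cite[Theorem A.1]{Wolff} are restated from memory, in our own normalization. No proof in this paper relies on them.}

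\begin{conj}[Wolff]\label{c:wolff}
Let $d\ge3$ and
\[
p=q=\frac{d^2-2d+2}d,\qquad r=\frac{d^2-2d+2}2.
\]
For every $\e>0$, the estimate $\|Xf\|_{L^q_\omega L^r_y}\le C_\e\|f\|_{W^{\e,p}}$ holds for $f$ supported in a fixed ball.
\end{conj}

Here $W^{\e,p}$ is the Sobolev space with $\e$ derivatives in $L^p$.

\subsection{Previous works}
Mixed norm estimates for the unrestricted X-ray transform go back to Oberlin--Stein \cite{OS}, Drury \cite{Drury} and Christ \cite{Christ84}. Wolff \cite[Theorem A.1]{Wolff} proved Conjecture~\ref{c:wolff} for $d=3,4$. For $d\ge5$ he obtained a partial result: the local estimates with equality in \eqref{c:ball} and \eqref{c:plank} hold for $p\le\frac{d+1}2$, again with a loss of $\e$ derivatives. We know of no later improvement of this range.

Subsequent work has mostly concerned other sets of directions. Directions on a well-curved curve were treated up to endpoints by Erdo\u gan \cite{Erdogan} and Christ--Erdo\u gan \cite{CE}. Dendrinos and Stovall \cite{DS} proved scale invariant bounds for polynomial curves, of restricted weak type at the endpoint; their setting includes light rays in $\R^3$. Erdo\u gan and Oberlin \cite{EO} obtained almost sharp estimates for certain two-dimensional sets of directions. Gressman \cite{Gressman} has given a general testing criterion for endpoint bounds of Radon-like operators in unmixed norms.

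\subsection{Main results}
We show that the answer to Wolff's question is negative in all the dimensions that he left open.

\begin{theorem}\label{t:false}
Conjecture~\ref{c:wolff} is false for every $d\ge5$. The conjectured estimate fails whenever $0\le\e<\frac{d-4}{d^2-2d+2}$.
\end{theorem}

The missing condition is $r\le2p$. Once it is added, nothing else is needed, even on the boundary.

\begin{theorem}\label{t:range}
Let $d\ge4$ and $1\le p,q,r\le\infty$. Then \eqref{main} holds locally if and only if \eqref{c:ball}, \eqref{c:plank} and
\begin{equation}\label{c:hyp}
r\le2p
\end{equation}
are satisfied. It holds globally if and only if, in addition, \eqref{c:ball} is an equality.
\end{theorem}

In particular, the restriction $p\le\frac{d+1}2$ in Wolff's partial result cannot be relaxed. The positive part of Theorem~\ref{t:range} comes from one endpoint estimate.

\begin{theorem}\label{t:end}
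Let $d\ge4$. Then \eqref{main} holds globally for
\[
(p,q,r)=(p_*,q_*,r_*):=\Big(\frac{d+1}2,\ \frac{(d-2)(d+1)}d,\ d+1\Big).
\]
\end{theorem}

For $d=4$ this is the estimate $L^{5/2}(\R^4)\to L^{5/2}_\omega L^5_y$. Thus in $3+1$ dimensions Conjecture~\ref{c:wolff} is true with $\e=0$ and with no condition on the support.

\medskip

\textbf{Novelty of the paper.}
The condition \eqref{c:hyp} comes from the hyperboloid $|x|^2-t^2=1$, which contains a $(d-3)$-dimensional family of light rays in every direction. Ruled quadrics are familiar obstacles in the Kakeya problem \cite{Tao,GZ}. Our observation is that for $d\ge5$ this one is a worse example for \eqref{main} than the cone.

For Theorem~\ref{t:end} we start from the geometric fact used by Wolff \cite[Section 1]{Wolff}: a ray meets a light cone transversally, unless it is nearly parallel to the generator that it hits. We exploit this by following chains of incident rays, as in Christ's method of refinements \cite{Christ98}. We work with entropy in place of level sets, using the duality of Carlen and Cordero-Erausquin \cite{CC} and conditionally independent sampling, as in \cite{KR,Szegedy}.

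This argument loses the logarithm of a quantity $\Delta$, which measures how much the relevant angles and lengths vary along a ray. The main new step is to bound $\Delta$ for any configuration that is close to extremal. If small and large angles occurred along the same ray, many rays would meet two narrow pieces of light cones. Since two lines in $\R^d$, $d\ge4$, lie in a hyperplane, the directions of those rays would be confined to a set of small measure.

\subsection{Unions of light rays}
Taking $f=\chi_E$ in Theorem~\ref{t:end} gives the following bound.

\begin{corollary}
Let $d\ge4$, $\lambda,m>0$, and let $E\subset\R^d$, $\Omega\subset\mathbb S^{d-2}$ be Borel sets. If $|\{y:X\chi_E(\omega,y)\ge\lambda\}|\ge m$ for every $\omega\in\Omega$, then
\[
|E|^2\gtrsim\lambda^{d+1}\,m\,|\Omega|^{\frac d{d-2}}.
\]
\end{corollary}

The $\delta$-neighborhood of a bounded piece of the hyperboloid has $\lambda\sim|\Omega|\sim1$, $m\sim\delta^2$ and $|E|\sim\delta$. Hence no construction of Besicovitch type can improve on it by more than a constant factor.

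\subsection*{Organization of the paper}
Section~\ref{s:nec} contains the examples and proves Theorem~\ref{t:false}. In Section~\ref{s:red} the positive results are reduced to an entropy inequality, Proposition~\ref{p:entropy}. Section~\ref{s:chains} derives this inequality from three geometric estimates for random chains, collected in Proposition~\ref{p:geom}. These are proved in Section~\ref{s:geom}. An elementary sublevel set bound is left to Appendix~\ref{s:app}.

\subsection*{Notational conventions}
\begin{itemize}
\item $a\lesssim b$: $a\le Cb$, with $C$ depending only on the dimension, the exponents and, in local estimates, the ball. We write $a\sim b$ if $a\lesssim b\lesssim a$.
\item $\chi_E$ and $|E|$: the indicator function and the measure of $E$. All functions are Borel.
\item $\log$: the logarithm to base $2$; $\log_+=\max\{\log,0\}$.
\item $\E$: expectation. Statements about densities are understood up to null sets.
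\end{itemize}

\section{Necessary conditions}\label{s:nec}

\begin{proposition}\label{p:nec}
Let $d\ge4$. If \eqref{main} holds locally, then \eqref{c:ball}, \eqref{c:plank} and \eqref{c:hyp} hold. If it holds globally, then \eqref{c:ball} is an equality.
\end{proposition}

\subsection{Proof of \texorpdfstring{\eqref{c:ball} and \eqref{c:plank}}{the ball and plank conditions}}
These two examples are standard. If $f$ is the indicator of the ball of radius $2\delta$ about the origin, then $Xf(\omega,y)\gtrsim\delta$ for $|y|\le\delta$. So \eqref{main} gives $\delta^{1+(d-1)/r}\lesssim\delta^{d/p}$, and \eqref{c:ball} follows as $\delta\to0$. In the global case we may also let $\delta\to\infty$, which forces equality.

Next, write $x=(x_1,x')\in\R\times\R^{d-2}$ and let $f$ be the indicator of
\[
\{(t,x):|t|\le1,\ |x_1-t|\le2\delta^2,\ |x'|\le2\delta\}.
\]
Then $Xf(\omega,y)=2$ if $|\omega-e_1|\le\delta$, $|y_1|\le\delta^2$ and $|y'|\le\delta$. Hence $\delta^{(d-2)/q+d/r}\lesssim\delta^{d/p}$ for small $\delta$, which is \eqref{c:plank}. \qed

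\subsection{Proof of \texorpdfstring{\eqref{c:hyp} and Theorem~\ref{t:false}}{the hyperboloid condition}}
Fix $\psi\in C_0^\infty((-2,2))$ with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$. For small $\delta>0$ put
\[
f_\delta(t,x)=\psi(t)\,\psi\Big(\frac{|x|^2-t^2-1}\delta\Big).
\]
The support of $f_\delta$ lies in a fixed ball and has measure $O(\delta)$. Along a light ray,
\[
|y+t\omega|^2-t^2-1=(|y|^2-1)+2t\,y\cdot\omega .
\]
Consequently $Xf_\delta(\omega,y)\ge2$ for every $\omega$ and every $y$ in
\[
Y_\omega=\big\{y\in\R^{d-1}:\big||y|^2-1\big|\le\delta/2,\ |y\cdot\omega|\le\delta/4\big\}.
\]
For each allowed value of $y\cdot\omega$, the component of $y$ orthogonal to $\omega$ ranges over a spherical shell of radius $\sim1$ and thickness $\sim\delta$. Thus $|Y_\omega|\sim\delta^2$, and
\begin{equation}\label{e:lower}
\|Xf_\delta\|_{L^q_\omega L^r_y}\gtrsim\delta^{2/r}.
\end{equation}
Since $\|f_\delta\|_p\lesssim\delta^{1/p}$, we obtain \eqref{c:hyp}. This completes the proof of Proposition~\ref{p:nec}.

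We also have $\|\nabla f_\delta\|_p\lesssim\delta^{1/p-1}$. By interpolation, $\|f_\delta\|_{W^{\e,p}}\lesssim\delta^{1/p-\e}$ for $0\le\e\le1$ and $1<p<\infty$. In view of \eqref{e:lower}, the estimate in Conjecture~\ref{c:wolff} requires
\[
\e\ge\frac1p-\frac2r=\frac{d-4}{d^2-2d+2}.
\]
This proves Theorem~\ref{t:false}. \qed

\begin{remark}
For the $\delta$-neighborhood of the cone, the set corresponding to $Y_\omega$ has measure $\sim\delta^{d/2}$. The two examples therefore give the same condition exactly when $d=4$.
\end{remark}

\section{Null coordinates and reductions}\label{s:red}

Since $X$ is a positive operator, we assume from now on that $f\ge0$.

\subsection{Interpolation and reduction to the endpoint}
We first deduce the sufficiency part of Theorem~\ref{t:range} from Theorem~\ref{t:end}. If $r\le p$, the local estimate holds for all $q$ by H\"older's inequality. Equality in \eqref{c:ball} then forces $p=r=1$, and in that case the global estimate follows from Fubini's theorem.

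Let $r>p$, and assume \eqref{c:ball} and \eqref{c:hyp}. Then there are $\theta_0,\theta_1,\theta_2\ge0$ with sum $1$ such that
\[
\Big(\frac1p,\frac1r\Big)=\theta_0(0,0)+\theta_1(1,1)+\theta_2\Big(\frac1{p_*},\frac1{r_*}\Big).
\]
If $f$ is supported in a ball $B$, H\"older's inequality along each ray gives
\[
Xf\le(X\chi_B)^{\theta_0}\,\big(X(f^p)\big)^{\theta_1}\,\big(X(f^{p/p_*})\big)^{\theta_2}.
\]
We estimate the three transforms in $L^\infty_\omega L^\infty_y$, $L^\infty_\omega L^1_y$ and $L^{q_*}_\omega L^{r_*}_y$, respectively. This gives \eqref{main} with $\frac1q=\frac{\theta_2}{q_*}=\frac d{d-2}(\frac1p-\frac1r)$, which is equality in \eqref{c:plank}. Smaller $q$ follow because the sphere has finite measure. If \eqref{c:ball} is an equality, then $\theta_0=0$ and the ball is not needed.

\subsection{A weighted estimate}
For the rest of the paper, $n=d-2\ge2$ and $p=p_*=\frac{n+3}2$. Set
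\[
\gamma(v)=(1,v,|v|^2/2)\in\R^{d},\qquad v\in\R^n.
\]
By the \emph{ray} $\ell=(v,y)\in\R^n\times\R^{n+1}$ we now mean the line $\{(0,y)+t\gamma(v):t\in\R\}$. We call $v$ its direction, write $\d\ell=\d v\,\d y$, and define
\[
Tf(\ell)=\int_\R f\big((0,y)+t\gamma(v)\big)\,\d t.
\]

The linear map $(t,x,u)\mapsto(t+u/2,x,t-u/2)$ of $\R\times\R^n\times\R$ sends $\gamma(v)$ to $(1+|v|^2/4)(1,\omega(v))$, where $\omega(v)$ is an inverse stereographic projection. The ball $|v|\le2$ corresponds to a hemisphere. The induced change of the variable $y$ is an invertible linear map depending continuously on $v$. After treating the other hemisphere by a reflection, we see that Theorem~\ref{t:end} follows from
\begin{equation}\label{e:T}
\|Tf\|_{L^{q_*}_vL^{2p}_y}\lesssim\|f\|_p,\qquad q_*=\frac{n(n+3)}{n+2}.
\end{equation}

We call a function $\phi\ge0$ on the space of rays \emph{admissible} if
\begin{equation}\label{e:adm}
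\int_{S\times\R^{n+1}}\phi\,\d\ell\le|S|^{2/n}\qquad\text{for every Borel set }S\subset\R^n .
\end{equation}

\begin{proposition}\label{p:weight}
For every admissible $\phi$ and every $f\ge0$,
\[
\int(Tf)^p\phi^{1/2}\,\d\ell\lesssim\int f^p .
\]
\end{proposition}

To obtain \eqref{e:T}, we may assume that $f$ is bounded and compactly supported. Put $g(v)=\|Tf(v,\cdot)\|_{2p}$. For a probability density $\rho$ on $\R^n$ let
\[
\phi(v,y)=\rho(v)^{1-\frac2n}\big(Tf(v,y)/g(v)\big)^{2p},
\]
with $\phi=0$ where $g=0$; if $n=2$, the first factor is read as $1$. By H\"older's inequality $\phi$ is admissible, so Proposition~\ref{p:weight} gives $\int g^p\rho^{\frac12-\frac1n}\,\d v\lesssim\|f\|_p^p$. Since $\frac12-\frac1n=1-\frac p{q_*}$, the supremum of the left side over $\rho$ is $\|g\|_{q_*}^p$.

\subsection{Duality}
An \emph{incidence} is a pair $(z,\ell)$ with $z\in\ell$. It can be described by the coordinates $(z,v)$, or by the coordinates $(\ell,t)$, where $z=(0,y)+t\gamma(v)$. Note that $t$ is the first coordinate of $z$, and that $\d z\,\d v=\d\ell\,\d t$.

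Let $P$ be a bounded, compactly supported probability density on the space of incidences. Denote its marginals by $P_1(z)=\int P\,\d v$ and $P_2(\ell)=\int P\,\d t$, and put
\[
\alpha(z,\ell)=\frac{P_2(\ell)}{P(z,\ell)},\qquad\beta(z,\ell)=\frac{P_1(z)}{P(z,\ell)},
\]
with $1/\alpha=1/\beta=0$ where $P=0$. Thus $1/\alpha$ is the conditional density of $t$ given $\ell$, and $1/\beta$ is the conditional density of $v$ given $z$. Since $P$, $P_1$ and $P_2$ are bounded and compactly supported, $\log\alpha$ and $\log\beta$ are integrable with respect to $P$.

\begin{proposition}\label{p:entropy}
Let $(z,\ell)$ be a random incidence with density $P$ as above. If $\phi$ is admissible and $\E|\log\phi(\ell)|<\infty$, then
\[
\mathcal D:=\E\log\big(\phi(\ell)\,\alpha(z,\ell)^{n+1}\beta(z,\ell)^2\big)\le C,
\]
where $C$ depends only on $n$.
\end{proposition}

This implies Proposition~\ref{p:weight}. Indeed, by monotone convergence we may take $f$ and $\phi$ to be simple functions with bounded supports. We may also assume that $\int f^p=1$ and that $I:=\int(Tf)^p\phi^{1/2}\,\d\ell$ is positive. Choose
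\[
P(z,\ell)=I^{-1}f(z)\,Tf(\ell)^{p-1}\phi(\ell)^{1/2}.
\]
Then $\alpha=Tf(\ell)/f(z)$. As $p-1=\frac{n+1}2$, we find $\phi^{1/2}\alpha^{\frac{n+1}2}\beta=IP_1(z)/f(z)^p$. Jensen's inequality now gives
\[
\tfrac12\mathcal D=\log I-\E\log\frac{f(z)^p}{P_1(z)}\ge\log I-\log\int f^p=\log I .
\]
Hence $I\lesssim1$. It remains to prove Proposition~\ref{p:entropy}.

\section{Further reduction to estimates for random chains}\label{s:chains}

Fix $P$ and $\phi$ as in Proposition~\ref{p:entropy}. No implicit constant below depends on them.

\subsection{Corners and chains}
A random \emph{corner} $(\ell,z,\tilde\ell)$ is obtained by choosing $z$ with density $P_1$, and then choosing the directions $v,\tilde v$ of two rays through $z$ independently with density $1/\beta(z,\cdot)$. Its law is symmetric in the two rays, and both $(z,\ell)$ and $(z,\tilde\ell)$ have density $P$. The \emph{scale} of the corner is the integer $j$ with $2^j\le|v-\tilde v|<2^{j+1}$.

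The scale is integrable. It is bounded above because $P$ has compact support. Moreover, $\beta(z,\tilde\ell)/|v-\tilde v|$ has finite expectation, since $|\cdot|^{-1}$ is locally integrable in $\R^n$. As $\log\beta$ is integrable, so is $\log_+|v-\tilde v|^{-1}$. We can therefore define
\[
J(\ell)=\E[\,j\mid\ell\,],\qquad A(\ell)=\E[\,\log\alpha(z,\ell)\mid\ell\,],
\]
and the finite quantities
\[
\Delta=\E|j-J(\ell)|+\E|\log\alpha(z,\ell)-A(\ell)|,\qquad\Lambda=\log(2+\Delta)\ge1.
\]

A \emph{chain} is a pair of corners $(\ell,z_1,\ell_1)$, $(\ell,z_2,\ell_2)$ with the same first ray. We write $v,v_1,v_2$ for the directions of $\ell,\ell_1,\ell_2$, and $j_1,j_2$ for the two scales. The first coordinate of $z_i$ is denoted by $t_i$. We use two laws on chains:
\begin{itemize}
\item under $\PP_\fr$, the corners are conditionally independent copies of the random corner given $\ell$;
\item under $\PP_\dg$, they are conditionally independent copies given $(\ell,j)$, so that $j_1=j_2$.
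\end{itemize}
If $\pi(j\mid\ell)$ is the conditional probability of the scale $j$ given $\ell$, then
\begin{equation}\label{e:RN}
\d\PP_\dg=\frac{\chi_{\{j_1=j_2\}}}{\pi(j_1\mid\ell)}\,\d\PP_\fr .
\end{equation}

For $i=1,2$ we abbreviate
\[
\alpha_i=\alpha(z_i,\ell),\quad\beta_i=\beta(z_i,\ell),\quad
\tilde\alpha_i=\alpha(z_i,\ell_i),\quad\tilde\beta_i=\beta(z_i,\ell_i).
\]
We also set $s=|t_1-t_2|$, $\cO=\{j_1\le j_2\}$, and
\begin{align*}
V&=\phi(\ell_2)\,\tilde\beta_2\,\alpha_2\,\beta_1\,s^n,\\
K&=2+\sum_{i=1,2}\Big(|j_i-J(\ell)|+|j_i-J(\ell_i)|+|\log\alpha_i-A(\ell)|+|\log\tilde\alpha_i-A(\ell_i)|\Big).
\end{align*}
Under either law $\E K=2+4\Delta$, and hence $\E\log K\lesssim\Lambda$. All the geometry that we need is contained in the next statement.

\begin{proposition}\label{p:geom}
For all $M,N\ge2$,
\begin{align}
\PP_\fr\big(K\le M,\ \alpha_2\ge Ns\big)&\lesssim MN^{-1},\label{g1}\\
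\PP_\fr\big(\cO,\ K\le M,\ V\ge N\big)&\lesssim MN^{-1},\label{g2}\\
\PP_\fr\big(\cO,\ K\le M,\ V\ge M^{-1},\ 2^{j_2-j_1}\tilde\alpha_2\ge Ns\big)&\lesssim M^2N^{-\frac1{4n}}.\label{g3}
\end{align}
\end{proposition}

We prove Proposition~\ref{p:geom} in Section~\ref{s:geom}, and assume it for the rest of this section.

\subsection{Comparison in logarithmic mean}
Tail bounds for $\PP_\fr$ give logarithmic bounds for both laws.

\begin{lemma}\label{l:transfer}
Let $c=\frac1{4n}$, and let $W\ge0$ and $H\ge2$ be almost surely finite functions of the chain such that
\[
\PP_\fr(H\le M,\ W\ge N)\lesssim M^2N^{-c}\qquad(M,N\ge2).
\]
Then $\E\log_+W\lesssim\Lambda+\E\log H$, where both expectations are taken under $\PP_\fr$, or both under $\PP_\dg$.
\end{lemma}

\begin{proof}
Put $Y=W^{c/2}H^{-3}$. Summing over dyadic $M$ and $N$ gives $\E_\fr Y\lesssim1$. Since $\E\log_+Y\le\log(1+\E Y)$, the claim follows for $\PP_\fr$. For $\PP_\dg$, write $\pi=\pi(j_1\mid\ell)$. By \eqref{e:RN} we have $\E_\dg[\pi Y]\le\E_\fr Y\lesssim1$. Also,
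\[
\E_\dg[\pi^{-1}K^{-2}]\le\E\sum_{j\in\Z}(2+|j-J(\ell)|)^{-2}\lesssim1.
\]
Now take $\log_+$ in the identity $W^{c/2}=(\pi Y)(\pi^{-1}K^{-2})K^2H^3$.
\end{proof}

For positive random variables and an event $G$, we write
\[
Y\preceq Y'\ \text{ on }G\qquad\text{if}\qquad\E\big[\chi_G\log_+(Y/Y')\big]\lesssim\Lambda .
\]
We write $Y\simeq Y'$ on $G$ if the reverse relation holds too, and we omit $G$ when it is the whole space. These relations are transitive. They can be multiplied, and raised to positive powers depending on $n$. We shall use four simple facts.

\begin{enumerate}
\item[(F1)] A relation on the whole space that involves only one corner is a statement about the law of the random corner. It therefore holds for either corner, under either law, and with the two rays of the corner exchanged.
\item[(F2)] If $Y\preceq1$ and $\E\log Y\ge0$, then $Y\simeq1$.
\item[(F3)] If each of at most three factors is $\preceq1$ on $G$ and their product is $\simeq1$ on $G$, then each factor is $\simeq1$ on $G$.
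\item[(F4)] Let $Y_1,Y_2$ have integrable logarithms and be conditionally independent given a $\sigma$-algebra $\mathcal G$. Let $Y_1^*$ have the same conditional law as $Y_1$ given $\mathcal G$. If $Y_1Y_2\simeq1$, then $Y_1\simeq Y_1^*$.
\end{enumerate}
Only (F4) needs a comment. Put $b=\E[\log Y_2\mid\mathcal G]$. Conditioning on $\mathcal G$ and $Y_1$ gives $\E|\log Y_1+b|\le\E|\log(Y_1Y_2)|\lesssim\Lambda$. The left side does not change when $Y_1$ is replaced by $Y_1^*$, and the triangle inequality gives the claim.

We apply Lemma~\ref{l:transfer} with $H=K$ to \eqref{g1}, to its mirror image with the corners exchanged, and to \eqref{g2}. Under both laws this gives
\begin{equation}\label{e:basic}
\alpha_1\preceq s,\qquad\alpha_2\preceq s,\qquad V\preceq1\ \text{ on }\cO .
\end{equation}

\subsection{Reduction from Proposition~\ref{p:entropy} to Proposition~\ref{p:geom}}
We may suppose that $\mathcal D\ge0$. We shall show that
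\begin{equation}\label{e:goal}
\mathcal D\lesssim\Lambda\qquad\text{and}\qquad\Delta\lesssim\Lambda .
\end{equation}
Since $\Delta$ is finite and $\Lambda=\log(2+\Delta)$, the second bound forces $\Delta\lesssim1$. The first then gives $\mathcal D\lesssim1$, as required.

\medskip
\noindent\emph{Step 1: chains with equal scales.}
We work under $\PP_\dg$, for which $\cO$ has probability one. Let
\[
U=V\,(\alpha_2/s)^n=\phi(\ell_2)\,\tilde\beta_2\,\alpha_2^{n+1}\beta_1 .
\]
Each incidence in the chain has density $P$, so $\E\log U=\mathcal D$. By \eqref{e:basic}, $U\preceq1$, which proves the first bound in \eqref{e:goal}. Since $\mathcal D\ge0$, (F2) and (F3) give
\begin{equation}\label{e:diag}
U\simeq1,\qquad V\simeq1,\qquad\alpha_2\simeq s\qquad\text{under }\PP_\dg .
\end{equation}

\medskip
\noindent\emph{Step 2: relations for one corner.}
The variable $\beta_1$ depends only on the first corner, and $U/\beta_1$ only on the second. We apply (F4) under $\PP_\dg$, with $\mathcal G$ generated by $(\ell,j_1)$ and with $Y_1=\beta_1$, $Y_2=U/\beta_1$, $Y_1^*=\beta_2$. This gives $\beta_1\simeq\beta_2$ under $\PP_\dg$, and therefore
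\begin{equation}\label{e:corner}
\big(\phi(\ell_2)\tilde\beta_2\big)\big(\alpha_2^{n+1}\beta_2\big)\simeq1 .
\end{equation}
Given $z_2$, the rays $\ell_2$ and $\ell$ are independent and identically distributed. We apply (F4) again, to the two brackets in \eqref{e:corner}, with $\mathcal G$ generated by $z_2$. We obtain $\phi(\ell_2)\tilde\beta_2\simeq\phi(\ell)\beta_2$. Together with (F1), this yields
\begin{equation}\label{e:incidence}
\phi(\ell)\,\alpha_i^{n+1}\beta_i^2\simeq1,\qquad i=1,2 .
\end{equation}
By (F1), both \eqref{e:corner} and \eqref{e:incidence} also hold under $\PP_\fr$.

\medskip
\noindent\emph{Step 3: the lengths do not vary along a ray.}
We now work under $\PP_\fr$. From \eqref{e:corner} we have $V\simeq(s/\alpha_2)^n\beta_1/\beta_2$. From \eqref{e:incidence} we have $\beta_1/\beta_2\simeq(\alpha_2/\alpha_1)^{\frac{n+1}2}$. Hence
\[
V\,\Big(\frac{\alpha_1}s\Big)^{\frac{n+1}2}\Big(\frac{\alpha_2}s\Big)^{\frac{n-1}2}\simeq1 .
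\]
Both exponents are positive. By \eqref{e:basic} and (F3),
\begin{equation}\label{e:free}
V\simeq1,\qquad\alpha_1\simeq s\simeq\alpha_2\qquad\text{on $\cO$, under }\PP_\fr .
\end{equation}
The event $\cO$ and its mirror image cover the whole space. By symmetry, we conclude that
\begin{equation}\label{e:osc1}
\E_\fr|\log\alpha_1-\log\alpha_2|\lesssim\Lambda .
\end{equation}

\medskip
\noindent\emph{Step 4: the angles do not vary along a ray.}
Let
\[
H=\max\{K,\chi_\cO V^{-1}\},\qquad W=\chi_\cO\,2^{j_2-j_1}\tilde\alpha_2/s .
\]
By \eqref{e:diag} and \eqref{e:free}, $\E\log H\lesssim\Lambda$ under both laws. So \eqref{g3} and Lemma~\ref{l:transfer} show that, under both laws,
\begin{equation}\label{e:gain}
2^{j_2-j_1}\tilde\alpha_2\preceq s\quad\text{on }\cO .
\end{equation}
Under $\PP_\dg$, this and \eqref{e:diag} give $\tilde\alpha_2\preceq\alpha_2$. That relation involves only one corner, so (F1) improves it to $\tilde\alpha_2\simeq\alpha_2$ under both laws. Under $\PP_\fr$, it follows from \eqref{e:free} that $\tilde\alpha_2\simeq s$ on $\cO$. Now \eqref{e:gain} becomes $2^{j_2-j_1}\preceq1$ on $\cO$, and by symmetry
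\begin{equation}\label{e:osc2}
\E_\fr|j_1-j_2|\lesssim\Lambda .
\end{equation}

Under $\PP_\fr$, the conditional expectations of $j_2$ and $\log\alpha_2$ given the first corner are $J(\ell)$ and $A(\ell)$. By Jensen's inequality, $\Delta$ is at most the sum of the left sides of \eqref{e:osc1} and \eqref{e:osc2}. This proves the second bound in \eqref{e:goal}. \qed

\section{Proof of Proposition~\ref{p:geom}}\label{s:geom}

Throughout this section the chain has law $\PP_\fr$.

\subsection{Two points on a ray}

\begin{lemma}\label{l:line}
Fix a ray $\ell$ and regard $\alpha=\alpha(z,\ell)$ as a function of $t$. For $t_0\in\R$, $\e>0$ and $M\ge2$,
\[
\int\chi_{\{|\log\alpha-A(\ell)|\le M,\ |t-t_0|\le\e\alpha\}}\,\frac{\d t}\alpha\lesssim M\e .
\]
\end{lemma}

\begin{proof}
The part of the domain on which $2^k\le\alpha<2^{k+1}$ lies in an interval of length $2^{k+2}\e$. It contributes at most $4\e$, and only $O(M)$ integers $k$ occur.
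\end{proof}

Given the first corner, $t_2$ has density $1/\alpha(\cdot,\ell)$. Thus \eqref{g1} is Lemma~\ref{l:line} with $t_0=t_1$ and $\e=N^{-1}$.

\subsection{A ray and a light cone}
We write $\sigma=(z_1,\ell_1)$ for the first incidence of the chain, and $\d\sigma=\d z_1\,\d v_1$. The point $z_2$ is the intersection of $\ell_2$ with the light cone whose vertex is $z_1$.

\begin{lemma}\label{l:density}
Almost surely, the pair $(\sigma,\ell_2)$ determines the chain. It has a density $\kappa$ with respect to $\d\sigma\,\d\ell_2$, and wherever $\kappa>0$,
\begin{equation}\label{e:kappa}
\kappa(\sigma,\ell_2)=\frac{2P(\sigma)\,\phi(\ell_2)}{V\,|v-v_2|^2}.
\end{equation}
\end{lemma}

\begin{proof}
The chain can be generated by choosing $\sigma$, $v$, $t_2$ and $v_2$ in this order. In these variables its density is $P(\sigma)/(\beta_1\alpha_2\tilde\beta_2)$.

Fix $\sigma$ and $v_2$, and put $w=v-v_2$, $h=t_2-t_1$. Let $(v_2,y_0)$ be the ray through $z_1$ with direction $v_2$. Since $z_2=z_1+h\gamma(v)$, the ray $\ell_2=(v_2,y_2)$ satisfies $(0,y_2-y_0)=h(\gamma(v)-\gamma(v_2))$, that is,
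\[
y_2-y_0=\big(hw,\ v_2\cdot hw+h|w|^2/2\big).
\]
Up to a translation and a shear, $(w,h)\mapsto y_2$ is therefore the map $(w,h)\mapsto(\xi,\eta)=(hw,h|w|^2/2)$. This map is injective on $\{h\ne0,\ w\ne0\}$, because $h=|\xi|^2/(2\eta)$ and $w=\xi/h$. Its Jacobian is
\[
\left|\det\begin{pmatrix}hI_n&w\\ hw^{\mathsf T}&|w|^2/2\end{pmatrix}\right|=\tfrac12|h|^n|w|^2=\tfrac12s^n|v-v_2|^2 .
\]
The change of variables and the definition of $V$ give \eqref{e:kappa}.
\end{proof}

On the event $\cO\cap\{K\le M\}$, the triangle inequality gives
\begin{equation}\label{e:loc}
|v_2-v_1|<2^{j_2+2},\qquad|j_2-J(\ell_1)|\le M .
\end{equation}
For the second bound we used $|j_2-J(\ell_1)|\le|j_2-J(\ell)|+|J(\ell)-j_1|+|j_1-J(\ell_1)|$. By \eqref{e:kappa}, \eqref{e:loc} and \eqref{e:adm},
\[
\E\big[V\chi_{\cO\cap\{K\le M\}}\big]
\le2\int P(\sigma)\sum_{j:\,|j-J(\ell_1)|\le M}2^{-2j}\int_{|v_2-v_1|<2^{j+2}}\phi(\ell_2)\,\d\ell_2\,\d\sigma
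\lesssim M .
\]
Markov's inequality proves \eqref{g2}.

\subsection{A ray and two light cones}
To prove \eqref{g3} we need a standard fact about quadratic polynomials, which is verified in Appendix~\ref{s:app}.

\begin{lemma}\label{l:sub}
Let $\mathcal Q\subset\R^n$ be a cube of side $h$, and let $Q(u)=a+b\cdot u+c|u|^2$ satisfy $\sup_{\mathcal Q}|Q|=1$. Then $|\nabla Q|\lesssim h^{-1}$ on $\mathcal Q$, and $|\{u\in\mathcal Q:|Q(u)|\le\e\}|\lesssim\e^{1/2}h^n$ for all $\e>0$.
\end{lemma}

Let $\mathcal E$ be the event in \eqref{g3}, and set $\e=N^{-1/2}$. For a dyadic cube $\tau\subset\R^n$ of side $2^j$, define
\[
\mathcal E_\tau=\mathcal E\cap\{j_2=j,\ v_1\in\tau\},\qquad
S_\tau=\{\sigma:v_1\in\tau,\ |j-J(\ell_1)|\le M\},\qquad
\mu_\tau=\int_{S_\tau}P .
\]
The events $\mathcal E_\tau$ partition $\mathcal E$. Each $\sigma$ lies in at most $2M+1$ of the sets $S_\tau$, so
\begin{equation}\label{e:mu}
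\sum_\tau\mu_\tau\lesssim M .
\end{equation}
Let $9\tau$ be the cube concentric with $\tau$ of side $9\cdot2^j$. By \eqref{e:loc}, on $\mathcal E_\tau$ we have $\sigma\in S_\tau$ and $v,v_1,v_2\in9\tau$. Put $\kappa_\tau=\kappa\chi_{\mathcal E_\tau}$. Since $V\ge M^{-1}$ on $\mathcal E$, Lemma~\ref{l:density} gives
\begin{equation}\label{e:ktau}
\kappa_\tau(\sigma,\ell_2)\le2M\,2^{-2j}\,P(\sigma)\chi_{S_\tau}(\sigma)\,\phi(\ell_2)\chi_{9\tau}(v_2).
\end{equation}
Our task is to estimate
\[
\PP_\fr(\mathcal E)=\sum_\tau\int\nu_\tau(\ell_2)\,\d\ell_2,\qquad\text{where}\quad\nu_\tau(\ell_2)=\int\kappa_\tau(\sigma,\ell_2)\,\d\sigma .
\]

We expand $\nu_\tau(\ell_2)^2$ as an integral over pairs $(\sigma,\sigma')$. Such a pair gives two chains that end with the same ray $\ell_2$. The quantities attached to the second chain carry a prime. We call the pair \emph{close} if
\[
|t_2-t_2'|\le\e\max\{\tilde\alpha_2,\tilde\alpha_2'\},
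\]
and \emph{separated} otherwise. Let $F_\tau(\ell_2)$ be the contribution of the separated pairs to $\nu_\tau(\ell_2)^2$.

\medskip
\noindent\emph{Close pairs.}
The incidence $(z_2,\ell_2)$ has density $P$. Hence, for almost every $\ell_2$, the image of $\kappa(\sigma',\ell_2)\,\d\sigma'$ under $\sigma'\mapsto t_2'$ is $P_2(\ell_2)\,\d t/\alpha(\cdot,\ell_2)$. On $\mathcal E_\tau$ we also have $|\log\tilde\alpha_2'-A(\ell_2)|\le M$. By symmetry it suffices to count the close pairs with $\tilde\alpha_2'\ge\tilde\alpha_2$. Fixing $\sigma$ and applying Lemma~\ref{l:line} to the ray $\ell_2$, we find
\[
\nu_\tau(\ell_2)^2\le F_\tau(\ell_2)+CM\e\,P_2(\ell_2)\,\nu_\tau(\ell_2).
\]
It follows that $\nu_\tau\le F_\tau^{1/2}+CM\e P_2$. If $\nu_\tau(\ell_2)>0$, then $|j-J(\ell_2)|\le M$ and $v_2\in9\tau$. For a given $\ell_2$ this leaves only $O(M)$ cubes $\tau$. Therefore
\begin{equation}\label{e:close}
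\PP_\fr(\mathcal E)\lesssim M^2\e+\sum_\tau\int F_\tau^{1/2}\,\d\ell_2 .
\end{equation}

\medskip
\noindent\emph{Separated pairs.}
Fix $\tau$ and $\sigma,\sigma'\in S_\tau$. Since $d\ge4$, there is a nonzero linear functional $\lambda$ on $\R^d$ that vanishes at the three vectors
\[
z_1-z_1',\qquad\gamma(v_1),\qquad\gamma(v_1').
\]
The polynomial $Q=\lambda\circ\gamma$ is nonzero, has the form required in Lemma~\ref{l:sub}, and does not depend on $\ell_2$. We normalize $\lambda$ so that $\sup_{9\tau}|Q|=1$.

Suppose that $\ell_2$ is a ray for which both chains belong to $\mathcal E_\tau$ and the pair is separated. Both $z_2$ and $z_2'$ lie on $\ell_2$, so
\[
(t_2-t_2')\gamma(v_2)=z_2-z_2'=(z_1-z_1')+(t_2-t_1)\gamma(v)-(t_2'-t_1')\gamma(v').
\]
As $Q(v_1)=0$ and $|v-v_1|<2^{j_1+1}$, the gradient bound in Lemma~\ref{l:sub} gives $|Q(v)|\lesssim2^{j_1-j}$. Similarly $|Q(v')|\lesssim2^{j_1'-j}$. We apply $\lambda$ to the last display and use the last condition in the definition of $\mathcal E$:
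\[
|t_2-t_2'|\,|Q(v_2)|\lesssim2^{j_1-j}s+2^{j_1'-j}s'\le N^{-1}(\tilde\alpha_2+\tilde\alpha_2').
\]
Because the pair is separated, $|Q(v_2)|\lesssim(\e N)^{-1}=\e$. By Lemma~\ref{l:sub}, the direction $v_2$ lies in a set of measure $O(\e^{1/2}2^{jn})$ that depends only on $\tau,\sigma,\sigma'$. By \eqref{e:adm}, the integral of $\phi$ over all such rays $\ell_2$ is $O(\e^{1/n}2^{2j})$.

We now use \eqref{e:ktau} for both chains and integrate in $\ell_2$ first. This gives
\[
\int_{\{\phi>0\}}\frac{F_\tau}\phi\,\d\ell_2\lesssim M^2\,2^{-4j}\mu_\tau^2\cdot\e^{1/n}2^{2j}.
\]
The function $F_\tau$ vanishes unless $\phi(\ell_2)>0$ and $v_2\in9\tau$. By the Cauchy--Schwarz inequality and \eqref{e:adm},
\[
\int F_\tau^{1/2}\,\d\ell_2\le\Big(\int_{\{\phi>0\}}\frac{F_\tau}\phi\,\d\ell_2\Big)^{\frac12}\Big(\int_{9\tau\times\R^{n+1}}\phi\,\d\ell_2\Big)^{\frac12}\lesssim M\e^{\frac1{2n}}\mu_\tau .
\]
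Inserting this in \eqref{e:close} and using \eqref{e:mu}, we obtain
\[
\PP_\fr(\mathcal E)\lesssim M^2\e^{\frac1{2n}}=M^2N^{-\frac1{4n}},
\]
which is \eqref{g3}. This completes the proof of Proposition~\ref{p:geom}, and with it the proofs of Theorems~\ref{t:end} and~\ref{t:range}. \qed

\appendix

\section{Proof of Lemma~\ref{l:sub}}\label{s:app}

Translations and dilations preserve the form of $Q$, so we may take $\mathcal Q=[-\frac12,\frac12]^n$. The gradient bound follows from the equivalence of norms on a finite-dimensional space. For the sublevel bound we may assume $\e<\frac12$. Put $c_0=\frac1{5n}$.

If $|c|\ge c_0$, then on each line parallel to the first axis $Q$ is a quadratic with leading coefficient $c$. On such a line the set $\{|Q|\le\e\}$ has length $O(\e^{1/2})$. If $|c|<c_0$ and $|b_k|\ge2c_0$ for some $k$, then $|\partial_kQ|\ge c_0$ on $\mathcal Q$, and the sublevel set has measure $O(\e)$. In the remaining case $|Q-a|\le\frac54nc_0=\frac14$ on $\mathcal Q$. Since $\sup_{\mathcal Q}|Q|=1$, this forces $|Q|\ge\frac12$ on $\mathcal Q$, and the sublevel set is empty. \qed

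\begin{thebibliography}{99}

\bibitem{CC} E. A. Carlen and D. Cordero-Erausquin, \emph{Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities}, Geom. Funct. Anal. \textbf{19} (2009), 373--405.

\bibitem{Christ84} M. Christ, \emph{Estimates for the $k$-plane transform}, Indiana Univ. Math. J. \textbf{33} (1984), 891--910.

\bibitem{Christ98} M. Christ, \emph{Convolution, curvature, and combinatorics: a case study}, Internat. Math. Res. Notices (1998), no.~19, 1033--1048.

\bibitem{CE} M. Christ and M. B. Erdo\u gan, \emph{Mixed norm estimates for a restricted X-ray transform}, J. Anal. Math. \textbf{87} (2002), 187--198.

\bibitem{DS} S. Dendrinos and B. Stovall, \emph{Uniform estimates for the X-ray transform restricted to polynomial curves}, J. Funct. Anal. \textbf{262} (2012), 4986--5020.

\bibitem{Drury} S. W. Drury, \emph{$L^p$ estimates for the X-ray transform}, Illinois J. Math. \textbf{27} (1983), 125--129.

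\bibitem{Erdogan} M. B. Erdo\u gan, \emph{Mixed-norm estimates for a restricted X-ray transform in $\R^4$ and $\R^5$}, Internat. Math. Res. Notices (2001), no.~11, 575--600.

\bibitem{EO} M. B. Erdo\u gan and R. Oberlin, \emph{Estimates for the X-ray transform restricted to 2-manifolds}, Rev. Mat. Iberoam. \textbf{26} (2010), 91--114.

\bibitem{Gressman} P. T. Gressman, \emph{Testing conditions for multilinear Radon--Brascamp--Lieb inequalities}, arXiv:2201.12201.

\bibitem{GZ} L. Guth and J. Zahl, \emph{Polynomial Wolff axioms and Kakeya-type estimates in $\R^4$}, Proc. Lond. Math. Soc. (3) \textbf{117} (2018), 192--220.

\bibitem{KR} S. Kopparty and B. Rossman, \emph{The homomorphism domination exponent}, European J. Combin. \textbf{32} (2011), 1097--1114.

\bibitem{OS} D. M. Oberlin and E. M. Stein, \emph{Mapping properties of the Radon transform}, Indiana Univ. Math. J. \textbf{31} (1982), 641--650.

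\bibitem{Szegedy} B. Szegedy, \emph{An information theoretic approach to Sidorenko's conjecture}, arXiv:1406.6738.

\bibitem{Tao} T. Tao, \emph{A new bound for finite field Besicovitch sets in four dimensions}, Pacific J. Math. \textbf{222} (2005), 337--363.

\bibitem{Wolff} T. Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. (2) \textbf{153} (2001), 661--698.

\end{thebibliography}

\end{document}
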